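# Norm groups of hypersurfaces over $p$-adic function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a finitely generated extension of $\mathbf Q_p$ of transcendence degree $n$, and let $X\subset\mathbf P^{N-1}_E$ be a hypersurface of degree $d$ with $N>d^{n+1}$. We show that $E^\times$ is generated by the norms from the finite extensions over which $X$ has a point. This is the property $C^1_{n+1}$ predicted by the conjecture of Kato and Kuzumaki. It extends a theorem of Wittenberg from $p$-adic fields to all their function fields, and it strengthens a theorem of Izquierdo and Lucchini Arteche on curves. The proof has two parts. We construct Galois invariant valuations on varieties of approximate zeros by letting jets collide. We then prove a balancing condition on arithmetic surfaces, which turns curves of approximate zeros into relations between norms.

## 1. Introduction

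**1.1.** We fix a prime number $p$. A *$p$-adic field* is a finite extension of $\mathbf Q_p$. A *$p$-adic function field in $n$ variables* is a finitely generated extension of $\mathbf Q_p$ of transcendence degree $n$. Its cohomological dimension is $n+2$.

**1.2. The conjecture of Kato and Kuzumaki.** For a scheme $X$ of finite type over a field $E$, let $N_q(X/E)$ be the subgroup of the Milnor group $K_q(E)$ generated by the norms from the finite extensions over which $X$ has a point. The field $E$ has property $C_i^q$ if $N_q(X/E')=K_q(E')$ for every finite extension $E'/E$ and every hypersurface $X\subset\mathbf P^{N-1}_{E'}$ of degree $d$ with $N>d^i$.

Kato and Kuzumaki [KK86] conjectured that a field of characteristic zero has property $C_i^q$ if and only if its cohomological dimension is at most $i+q$. There are counterexamples over very large fields, see [CTM04], and the question is now studied for the fields of arithmetic geometry. For a $p$-adic function field in $n$ variables and $q=1$, it predicts property $C^1_{n+1}$.

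**1.3. Earlier work.** Wittenberg [Wit15] proves $C_1^1$ for $p$-adic fields, which is the case $n=0$. Izquierdo [Izq18] proves the whole conjecture for complex function fields. For $n=1$, Izquierdo and Lucchini Arteche [ILA22] establish $C_2^2$, which is weaker than the predicted $C_2^1$. Gambardella [Gam25] studies function fields over higher local fields, and transfer principles are developed in [GS25, GK26]. For a single quadric, the prediction follows from Leep's computation of the $u$-invariant [Lee13], which builds on [HB10]. As far as we know, $C^1_{n+1}$ was open for every $n\ge1$.

**1.4. Goal.** We prove the conjecture for $q=1$ over all $p$-adic function fields.

**Theorem 6.4.** *Let $E$ be a $p$-adic function field in $n\ge1$ variables, and let $X\subset\mathbf P^{N-1}_E$ be defined by $r$ forms of degree $d$. If $N>rd^{n+1}$, then $N_1(X/E)=E^\times$. In particular, $E$ has property $C^1_{n+1}$.*

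The scheme $X$ may be singular, and $p$ may divide $d$. The projection formula gives $C^q_{n+1}$ for all $q\geq1$, and so recovers property $C_2^2$ for curves. We do not treat the predicted properties $C^q_{n+2-q}$ with $q\ge2$.

**1.5. Approximate zeros.** In §3 we consider $R$ forms of degree $D$ in $M$ variables modulo $\pi^m$, where $\pi$ is a uniformizer of a $p$-adic field. Their zeros form a variety over the residue field. Theorem 3.2 shows that the primitive zeros contain a geometrically irreducible subvariety if $M>mRD$. It also controls what happens when the forms depend on a parameter.

The strategy is modelled on Kollár's use of log canonical centres for Ax's conjecture in characteristic zero [Kol07]. We replace vanishing theorems by dimension counts on jet schemes, in the spirit of Mustață [Mus02]. Colliding jets is the factorization construction of Beilinson and Drinfeld [BD04]. The convexity that results is analogous to that of Xu and Zhuang [XZ21]. Passing to large unramified extensions of prime-to-$\ell$ degree is an idea from [HB10, Lee13].

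**1.6. Balancing.** The theorem reduces to the vanishing of certain characters of $k(t)^\times$, for a $p$-adic field $k$. We view such a character as a function on the closed points of the line. In §4, Lichtenbaum's duality shows that on every curve where the forms have a zero, this function is locally the valuation of a rational function. Approximate zeros produce such curves near every valuation of a suitable arithmetic surface. In §5 we show that the slopes of these local descriptions balance along exceptional curves, which forces the function to be constant. The proof is completed in §6.

## 2. Preliminaries

**2.1. Notation and conventions.** A *system of type $(N,r,d)$* is an $r$-tuple of forms of degree $d\ge1$ in $N$ variables. It is *isotropic* over a field if it has a non-trivial zero there. Valuation rings may have any rank. We write their valuations multiplicatively and put $\|x\|=\max|x_i|$. The henselization of a local ring $R$ is denoted by $R^h$.

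By the Lang–Weil estimates, a geometrically irreducible variety over an infinite algebraic extension of $\mathbf F_p$ has a Zariski dense set of rational points.

**2.2. Results from the literature.** Besides resolution of singularities in characteristic zero and Bertini's theorem, we use the following.

- **(a)** [Lan52, Nag57] A system of type $(N,r,d)$ with $N>rd$ over a $p$-adic field is isotropic over a finite unramified extension.
- **(b)** [Wit15] Every $p$-adic field has property $C_1^1$.
- **(c)** [Lic69] Let $C$ be a smooth connected projective curve over a $p$-adic field. The pairing $(\alpha,y)\mapsto\operatorname{inv}\alpha(y)$, for closed points $y$, identifies $\operatorname{Br}(C)$ with the group of homomorphisms $\operatorname{Pic}(C)\to\mathbf Q/\mathbf Z$ of finite order.
- **(d)** [Tem13, Theorem 1.3.2] Let $V$ be an integral affine variety over a perfect field $\kappa$, and let $v$ be a valuation of $\kappa(V)/\kappa$ centred on $V$. There is a smooth integral variety $Y$ dominating $V$ such that $\kappa(Y)/\kappa(V)$ is finite and purely inseparable and the extension of $v$ is centred on $Y$.
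- **(e)** [Abh56] The union of an infinite sequence of successive quadratic transforms of a two-dimensional regular local ring is a valuation ring.

**2.3. Iterated systems.** We recall a construction of Lang and Nagata. Let $f$ have type $(N,r,d)$. Divide $N^s$ variables into blocks of size $N$ and apply $f$ to each block. Divide the resulting values into blocks of size $N$ again, and continue. After $s$ steps we obtain a system $f^{[s]}$ of type $(N^s,r^s,d^s)$.

If $f$ is anisotropic over a field, then so is $f^{[s]}$. If $\|f(x)\|\ge\varepsilon\|x\|^d$ for all $x$ over a valued field, where $\varepsilon\le1$, then
$$\|f^{[s]}(x)\|\ge\varepsilon^{sd^s}\|x\|^{d^s}.\tag{2.3.1}$$

The next lemma is the usual count of Tsen and Lang.

**Lemma 2.4.** *Let $E/F$ be a finitely generated extension of transcendence degree $j$ in characteristic zero, with $F$ algebraically closed in $E$. Let $f$ be a system of type $(N,r,d)$ over $E$ with $N>rd^{i+j}$. There is a system $f'$ over $F$ of type $(N',r',d)$ with $N'>r'd^i$ and the following property. If $f'$ is isotropic over a finite extension $F'/F$, then $f$ is isotropic over the field $E\otimes_FF'$.*

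*Proof.* Choose a finite-dimensional $F$-subspace $U\subset E$ containing $1$, the coefficients of $f$, and generators of $E/F$. Then $\dim U^a\sim ca^j$ for some $c>0$. The map $f:(U^a)^N\to(U^{da+1})^r$ is given by forms of degree $d$ over $F$. For large $a$ they form the required system. ∎

We also need a uniform version of Greenberg's theorem [Gre66]. The ultraproduct method used to prove it is well known; compare [MB12].

**Lemma 2.5.** *Let $f$ be a system of type $(N,r,d)$ over a domain $\mathcal A$ of characteristic zero. There is a non-zero $\Delta\in\mathcal A$ with the following property. Let $O\supset\mathcal A$ be a henselian valuation ring in which $p$ is not a unit. If $f$ is anisotropic over $H=\operatorname{Frac}O$, then $\|f(x)\|\ge|\Delta|\,\|x\|^d$ for all $x\in H^N$.*

*Proof.* Otherwise, for every $\Delta\ne0$ there are such a ring $O_\Delta$ and a vector $x_\Delta$ of norm one with $f(x_\Delta)\equiv0\bmod\Delta$, while $f$ is anisotropic over $\operatorname{Frac}O_\Delta$. Take an ultrafilter on $\mathcal A\setminus\{0\}$ which contains the set of multiples of each element. The ultraproduct $O$ is a henselian valuation ring containing $\mathcal A$, and $f$ is anisotropic over its fraction field. There is a vector $x$ of norm one with $f(x)\equiv0$ modulo $\mathfrak p=\bigcap_{\Delta\neq0}\Delta O$.

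As $p$ is not a unit, $O\setminus\mathfrak p$ is the set of divisors of non-zero elements of $\mathcal A$. Hence $\mathfrak p$ is prime, and $O_{\mathfrak p}$ is a henselian local ring containing $\operatorname{Frac}\mathcal A$. Its residue field has characteristic zero, so it lifts to a subfield of $O_{\mathfrak p}$ containing $\operatorname{Frac}\mathcal A$. The reduction of $x$ gives a non-trivial zero of $f$ in this subfield, a contradiction. ∎

**Lemma 2.6.** *Let $f$ be a system of type $(N,r,d)$ with $N>rd$ over a $p$-adic field $k$. For every prime $\ell$, it is isotropic over a finite extension whose residue degree is prime to $\ell$. The norms from the finite extensions over which $f$ is isotropic generate $k^\times$.*

*Proof.* Suppose that the first claim fails. Choose $s$ with $N^s>\ell r^sd^s$, and $a$ with $r^s\le\ell^a<\ell r^s$. Substitute $f^{[s]}$, completed by zeros, into the norm form of the unramified extension of degree $\ell^a$. The resulting form has more variables than its degree. It is anisotropic over every extension of residue degree prime to $\ell$. So all norms from its splitting fields have valuation divisible by $\ell$, contrary to 2.2(b).

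The second claim follows from the first and 2.2(a), since units are norms from every unramified extension. ∎

## 3. Varieties of approximate zeros

In this section, $K$ is a $p$-adic field with uniformizer $\pi$ and residue field $\mathbf F$, and $m\ge1$ is an integer.

**3.1. Digits.** For a perfect $\mathbf F$-algebra $P$, put
$$\Lambda(P)=(\mathcal O_K/\pi^m)\otimes_{W(\mathbf F)}W(P).$$
This is the unique flat $\mathcal O_K/\pi^m$-algebra with reduction $P$. Each element has a unique expansion $z=\sum_{i<m}[z_i]\pi^i$, and we call the $z_i\in P$ its *digits*. Multiplication by $[c]$ multiplies all digits by $c$. The binomial formula gives
$$z^{p^m}=[z_0]^{p^m},\qquad z^l\in[z_0]^{l-m}\Lambda(P)\quad(l\ge m).\tag{3.1.1}$$

Let $\kappa\supset\mathbf F$ be a perfect field. The digits identify $\bar\Lambda:=\Lambda(\bar\kappa)$ with $\mathbf A^m(\bar\kappa)$. Sums and products are given by polynomials over $\mathbf F$ in $p$-power roots of the digits. Such maps become morphisms after composition with a power of Frobenius, so the usual dimension theory applies to them.

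Let $\Phi$ be a system of type $(M,R,D)$ over $\Lambda(\kappa)[t]$. Let
$$S\subset\mathbf A^1\times\mathbf A^{mM}$$
be the reduced closed $\kappa$-subscheme of pairs $(T,x)$ with $\Phi([T],x)=0$. We call a subset of $\bar\Lambda^M$ *thin* if its reduction modulo $\pi$ lies in a finite union of linear subspaces of $\bar\kappa^M$ of codimension greater than $mRD$.

**Theorem 3.2.** *There are a smooth integral $\kappa$-variety $Y$, a morphism $(T,x):Y\to S$, and a geometrically irreducible closed subvariety $Y_0\subset Y$ with the following properties.*

1. *The function $T$ vanishes on $Y_0$, but not on $Y$.*
2. *The set $x(Y_0(\bar\kappa))$ is not thin.*

We prepare the proof with two lemmas on jets.

**3.3. Jets and seminorms.** Fix an integer $\lambda\ge D$. For a positive multiple $a$ of $p^m$, put
$$J_a=\{\gamma\in(\bar\Lambda[u]/u^{\lambda a})^M\mid\Phi(u^a,\gamma)=0\}.$$
A *family of level $a$* is an irreducible closed subset $C\subset J_a$ containing $0$. Let $\tilde C\subset\bar\Lambda[u]^M$ be its preimage.

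Let $\mathcal P$ be the perfection of the coordinate ring of $\mathbf A^1\times\mathbf A^{mM}$ over $\bar\kappa$. Let $P$ be the perfection of $\bar\kappa[u_0,\dots,u_{m-1}]$, and put $\mathbf u=\sum[u_i]\pi^i\in\Lambda(P)$. For $G\in\mathcal P$ define
$$v_C(G)=\inf_{\gamma\in\tilde C}\operatorname{ord}_{u_0}G\bigl(u_0^a,\gamma(\mathbf u)\bigr),\qquad|G|_C=\exp(-v_C(G)/a).$$

The elements of $\tilde C$ of degree at most a given large integer form an irreducible variety. On it the order takes its minimum on a dense open set. Letting the bound grow, we see that $|\cdot|_C:\mathcal P\to[0,1]$ is a multiplicative ultrametric seminorm, trivial on $\bar\kappa^\times$. By (3.1.1), we have $\mathbf u^a=[u_0^a]$ and
$$|T|_C=e^{-1},\qquad|G|_C\le e^{1-\lambda}\ \text{ for every digit $G$ of }\Phi([T],x).\tag{3.3.1}$$

**Lemma 3.4.** *For families $C_1,C_2$ of level $a$, there is a family $C$ of level $2a$ with $\dim C=\dim C_1+\dim C_2$ and $|G|_C^2\le|G|_{C_1}|G|_{C_2}$ for all $G\in\mathcal P$.*

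*Proof.* Put $l=\lambda a$, and $q_s=u(u-[s])$ for $s\in\bar\kappa$. If $s\ne0$, then $q_s$ is a local parameter at both of its roots. So there is an isomorphism
$$\bar\Lambda[u]/(q_s^l)\simeq\bar\Lambda[z]/(z^l)\times\bar\Lambda[z]/(z^l),\qquad q_s\mapsto(z,z).$$
Its matrix and the inverse matrix have Laurent polynomials in $[s]$ as entries.

Let $\mathcal C$ be the set of pairs $(s,\gamma)$ with $s\neq0$ and $\gamma\in\bar\Lambda[u]^M$ of degree less than $2l$, such that $\gamma$ maps to $C_1\times C_2$. It is irreducible of dimension $1+\dim C_1+\dim C_2$, and it contains all pairs $(s,0)$ with $s\ne0$. Let $C$ be an irreducible component through $0$ of the fibre of its closure over $s=0$. Then $C$ has the stated dimension. The condition that $q_s^l$ divides $\Phi(q_s^a,\gamma)$ is closed and holds on $\mathcal C$. As $q_0=u^2$, we get $C\subset J_{2a}$.

Now fix $G\in\mathcal P$, a vector $\eta\in\bar\Lambda[u]^M$, and numbers $b_i\in\mathbf Z[1/p]$ with $0\le b_i\le v_{C_i}(G)$. We claim that for $(s,\gamma)\in\mathcal C$,
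$$u_0^{b_1}(u_0-s)^{b_2}\quad\text{divides}\quad G\bigl((u_0(u_0-s))^a,\ (\gamma+q_s^l\eta)(\mathbf u)\bigr).\tag{3.4.1}$$

Let $[c]$ be the root of $q_s$ belonging to $C_i$. Modulo any prescribed power of $u-[c]$, the vector $\gamma+q_s^l\eta$ agrees with $\gamma_i(q_s)$ for some $\gamma_i\in\tilde C_i$. By (3.1.1), the digits of their values at $\mathbf u$ then agree modulo any prescribed power of $u_0-c$. The element $G(u_0^a,\gamma_i(\mathbf u))$ is divisible by $u_0^{b_i}$. Substituting the digits of $q_s(\mathbf u)$ for those of $\mathbf u$ replaces $u_0$ by $u_0(u_0-s)$. So the right side of (3.4.1) is divisible by $(u_0-c)^{b_i}$, which proves the claim.

Condition (3.4.1) is closed in $(s,\gamma)$, because it expresses divisibility by a monic polynomial in some $u_0^{1/p^j}$. It therefore holds for $s=0$ and $\gamma\in C$. Every element of $\tilde C$ has the form $\gamma+u^{2l}\eta$, so $v_C(G)\ge b_1+b_2$. ∎

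**Lemma 3.5.** *Let $C$ be a family of level $a$. Let $V\subset\mathcal P$ be a space of linear forms in the zeroth digits of $x$, with $\dim V>mRD$. Suppose that $v_C\ge b$ on $V$ for an integer $0\le b\le a$. Then there is a family of level $a$ and dimension at least $\dim C+b$.*

*Proof.* Divisibility of $\gamma$ by $u^b$ is expressed by $mMb$ linear equations in the digits of its coefficients. A space of dimension $b\dim V$ of these equations already holds on $C$. Multiplication by $u^b$ forgets $mMb$ digits and shifts the others. Hence
$$C'=\{\gamma\in(\bar\Lambda[u]/u^{\lambda a})^M\mid u^b\gamma\in C\}$$
has dimension at least $\dim C+b\dim V$ at the origin.

By homogeneity, $u^{Db}\Phi(u^a,\gamma)=0$ on $C'$. So $C'\cap J_a$ is cut out in $C'$ by $mRDb$ equations, and it contains the origin. Its dimension there is at least $\dim C+b$. ∎

*Proof of Theorem 3.2.* Fix $\lambda\geq D$, a number $0<\varepsilon<1$, and a finite-dimensional subspace $U\subset\mathcal P$ stable under $\operatorname{Gal}(\bar\kappa/\kappa)$. Let $c\le mM\lambda$ be the supremum of $\dim(C)/a$ over all families of all levels. Let $\mathcal F$ be the set of families with $\dim(C)/a\ge c-\varepsilon$. It is stable under the Galois group and under the construction of Lemma 3.4. For $C\in\mathcal F$ and every $V$ as in Lemma 3.5, that lemma gives
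$$\max_{G\in V}|G|_C\ge e^{-\varepsilon}.\tag{3.5.1}$$

The balls of $|\cdot|_C$ form a flag in $U$. Let $\Sigma(C)$ be the minimum of $\sum|G_i|_C$ over all bases $(G_i)$ of $U$. It is attained by every basis adapted to the flag. Choose $C\in\mathcal F$ with $\Sigma(C)\le\inf_{\mathcal F}\Sigma+\varepsilon^2/2$.

Let $\sigma$ be a Galois automorphism, so that $\Sigma(\sigma C)=\Sigma(C)$. Take a basis $(G_i)$ adapted to the flags of both $C$ and $\sigma C$. Lemma 3.4 gives
$$\inf_{\mathcal F}\Sigma\ \le\ \sum_i|G_i|_C^{1/2}|G_i|_{\sigma C}^{1/2}\ =\ \Sigma(C)-\frac12\sum_i\bigl(|G_i|_C^{1/2}-|G_i|_{\sigma C}^{1/2}\bigr)^2.$$
Each difference in the last sum is therefore at most $\varepsilon$ in absolute value. Both seminorms of $\sum c_iG_i$ are computed as a maximum over the indices with $c_i\neq0$. Thus
$$\bigl||G|_C^{1/2}-|\sigma^{-1}G|_C^{1/2}\bigr|\le\varepsilon\qquad\text{for all $G\in U$ and all $\sigma$.}\tag{3.5.2}$$

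The multiplicative ultrametric seminorms $\mathcal P\to[0,1]$ form a compact space. Conditions (3.3.1), (3.5.1) and (3.5.2) are closed. Letting $\lambda$ and $U$ grow and $\varepsilon$ tend to zero, we obtain a Galois invariant seminorm $|\cdot|$. It vanishes on the ideal of $S$, it satisfies $|T|=e^{-1}$, and its maximum on every $V$ as above is $1$.

This seminorm induces a valuation on the function field of an integral closed subvariety of $S$. We claim that $\kappa$ is algebraically closed in its residue field. Suppose that a quotient $G_1/G_2$ of polynomials over $\kappa$ has residue $\xi\in\bar\kappa$. Then $|G_1-\xi G_2|<|G_2|$. By invariance the same holds for every conjugate of $\xi$, so $\xi\in\kappa$.

Choose $Y$ as in 2.2(d), and let $Y_0$ be the closure of the centre. Since $\kappa$ is perfect, the claim shows that $Y_0$ is geometrically irreducible. Property (1) follows from $0<|T|<1$.

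If $x(Y_0(\bar\kappa))$ were thin, then some space $V$ as in Lemma 3.5 would vanish on it. The image of $Y_0$ in $S$ is geometrically irreducible, so its closure is also the centre of $|\cdot|$ over $\bar\kappa$. We would get $|G|<1$ for all $G\in V$, a contradiction. ∎

We need the following auxiliary consequence.

**Corollary 3.6.** *Let $K'$ be an infinite unramified algebraic extension of a $p$-adic field. Every system $f$ of type $(N,r,d)$ over $K'$ with $N>rd^2$ is isotropic.*

*Proof.* We may assume that $f$ is defined over $\mathcal O_K$, with $K'/K$ unramified. If $f$ is anisotropic over $K'$, then Lemma 2.5 gives $h\geq0$ with $\|f(x)\|\ge|\pi|^h\|x\|^d$. Put $m=hsd^s+1$, with $s$ so large that $N^s>mr^sd^s$.

Apply Theorem 3.2 to $f^{[s]}$ over the residue field of $K'$. The set of vectors divisible by $\pi$ is thin. So a general rational point of $Y_0$ gives a vector $x$ of norm one with $\|f^{[s]}(x)\|\le|\pi|^m$. This contradicts (2.3.1). ∎

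## 4. Characters which vanish on norms

In this section we fix a function field $F$ in one variable whose field of constants is a $p$-adic field $k$. We also fix $t\in F\setminus k$ and a system $f$ over $F$ of type $(N,r,d)$ with $N>rd^2$.

**4.1. Splitting fields.** We call an extension $H/k(t)$ *splitting* if $f$ is isotropic over every factor of $F\otimes_{k(t)}H$. Let $\mathcal N\subset k(t)^\times$ be generated by the norms from finite splitting extensions. We will show that $\mathcal N=k(t)^\times$.

Lemma 2.4 gives a system $f'$ over $k$ of type $(N',r',d)$ with $N'>r'd$. If $f'$ is isotropic over a finite extension $L/k$, then $L(t)$ is splitting. By Lemma 2.6 we have $k^\times\subset\mathcal N$. By 2.2(a) we may fix $\nu\geq1$ such that $f'$ is isotropic over the unramified extension $k_\nu$ of degree $\nu$.

The group $k(t)^\times/\mathcal N$ is killed by $\nu$. So it suffices to show that every homomorphism
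$$\beta:k(t)^\times/\mathcal N\to\tfrac1\ell\mathbf Z/\mathbf Z$$
is zero, for every prime $\ell$. We fix $\ell$ and $\beta$. The case $\ell=p$ is allowed.

**4.2.** For a finite extension $L/k$ and $c\in L$, put
$$\beta_L(c)=\beta\bigl(N_{L(t)/k(t)}(t-c)\bigr),\qquad\beta_L(\infty)=0.$$
These values determine $\beta$. They satisfy
$$\beta_{L'}(c)=[L':L]\,\beta_L(c)\quad\text{for finite }L'/L,\tag{4.2.1}$$
$$\beta_L=0\quad\text{if $f'$ is isotropic over }L.\tag{4.2.2}$$
By (4.2.1), equalities between values of $\beta_L$ may be checked after an extension of degree prime to $\ell$.

For $c\in L^\times$, let $\langle c\rangle_L\in\mathbf Z$ be the normalized additive valuation of $N_{L/k}(c)$ in $k$. It is the normalized valuation of $c$ in $L$, multiplied by the residue degree of $L/k$.

**Proposition 4.3.** *Let $C$ be the smooth projective curve over $k$ of a finite splitting extension of $k(t)$. Every point of $C$ has an affine open neighbourhood $U$ with a unit $g\in\mathcal O(U)^\times$ such that*
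$$\beta_L(t(y))=\tfrac1\nu\langle g(y)\rangle_L\quad\text{in }\mathbf Q/\mathbf Z$$
*for all finite $L/k$ and all $y\in U(L)$.*

*Proof.* For a non-zero rational function $\phi$ on $C$, we have
$$\sum_y\operatorname{ord}_y(\phi)\,\beta_{k(y)}(t(y))=\beta(N_{k(C)/k(t)}\phi)=0.$$
By 2.2(c) and (4.2.1), there is $\alpha\in\operatorname{Br}(C)$ with $\operatorname{inv}\alpha(y)=\beta_L(t(y))$ for all $y\in C(L)$. By (4.2.2) and 2.2(c) again, $\alpha$ vanishes on $C\otimes_kk_\nu$.

Over a local ring of $C$, a class split by this cyclic étale extension is the class of a cyclic algebra $(k_\nu/k,g)$ with $g$ a unit. The equality extends to a neighbourhood. With Frobenius as the generator, the invariant of this algebra at $y\in U(L)$ is $\frac1\nu\langle g(y)\rangle_L$. ∎

**Lemma 4.4.** *Let $K/k$ be finite and let $c\in K$. There are a finite extension $L/K$ of degree prime to $\ell$ and elements $c'\in L\setminus\{c\}$, arbitrarily close to $c$, with $\beta_L(c')=\beta_L(c)$.*

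*Proof.* Let $Z$ be the Weil restriction to $k(t)$ of the projective scheme $f=0$. An extension of $k(t)$ is splitting if and only if $Z$ has a point over it. Stratify $Z$ into smooth connected subschemes $Z_j$. Choose smooth integral projective $k$-varieties $Y_j\to\mathbf P^1$ whose generic fibres contain the $Z_j$ as dense open subschemes.

Let $K'$ be the maximal unramified extension of $K$ of degree prime to $\ell$. Corollary 3.6 applies to all finite extensions of $K'$. Spreading out, we see that for all but finitely many $c'\in K'$, some $Y_j$ has a $K'$-point over $c'$.

The same then holds over $c$. Indeed, the fibres of $Y_j$ near $c$ are defined by forms of a common degree whose coefficients vary continuously. By Lemma 2.5, a small perturbation of an anisotropic system over $K'$ is anisotropic.

So some $Y_j$ has an $L$-point $y$ over $c$, with $L\subset K'$ finite over $K$. Choose an integral curve in $Y_j$ through $y$, smooth at $y$, whose generic point lies in $Z_j$. Its function field is splitting. By Proposition 4.3, $\beta_L\circ t$ is constant on its $L$-points near $y$. The implicit function theorem gives the required $c'$. ∎

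## 5. A balancing condition on arithmetic surfaces

In this section, $K/k$ is finite with uniformizer $\pi$. We consider an integral smooth affine $\mathcal O_K$-scheme $\mathcal B=\operatorname{Spec}A$ whose special fibre $B$ is a connected curve. Let $\theta$ be a function with values in $\mathbf Q/\mathbf Z$, defined on $\mathcal B(\mathcal O_L)$ for all finite $L/K$.

**5.1. Infinitely near rings.** An *infinitely near ring* is a ring $R$ obtained from the local ring of $\mathcal B$ at a closed point of $B$ by finitely many quadratic transforms at closed points. It is regular of dimension two. It has *adapted parameters*, meaning regular parameters in which $\pi$ is a unit times a monomial. We write $\deg R$ for the degree of its residue field over that of $k$.

A *point* of $R$ is a local $\mathcal O_K$-homomorphism $y:R\to\mathcal O_L$. It extends to $R^h$. We say that $g\in R^h[1/\pi]^\times$ *represents $\theta$ on $R$* if
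$$\theta(y)=\tfrac1\nu\langle y(g)\rangle_L$$
for all points $y$ of $R$. If such a $g$ exists, we call $R$ *good*. Since $R^h$ is factorial, we may then take $g$ to be a Laurent monomial in those adapted parameters which divide $\pi$.

**Definition 5.2.** We call $\theta$ *locally monomial* if the following holds for every valuation ring $O\supset A$ of $\operatorname{Frac}A$ in which $\pi$ is not a unit. There is $g_O\in O^h[1/\pi]^\times$ such that, for every infinite sequence $R_0\subset R_1\subset\cdots$ of successive quadratic transforms of an infinitely near ring with union $O'\subset O$, the element $g_O$ represents $\theta$ on $R_j$ for large $j$.

To make sense of this, note that $O'$ is a valuation ring by 2.2(e), and $O=O'_{\mathfrak p}$ with $\pi\in\mathfrak p$. The corresponding localization of $O'^h$ is henselian. So there is a natural map
$$O^h[1/\pi]\to O'^h[1/\pi]=\varinjlim R_j^h[1/\pi].$$

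**Lemma 5.3.** *Let $\theta$ be locally monomial. Let $R$ have adapted parameters $z,z'$ with $z\mid\pi$, and suppose that $z^\alpha z'^\mu$ represents $\theta$ on $R$. Put $O=R_{(z)}$. Let $\omega$ be the order of $g_O$, and let $\mu'$ be the order of the residue of $g_O/z^\omega$ with respect to the discrete valuation ring $R/(z)$. Then*
$$(\alpha-\omega)\deg R\equiv(\mu-\mu')\deg R\equiv0\pmod\nu.$$

*Proof.* Consider the quadratic transforms $R_j=R[z/z'^j]_{(z',\,z/z'^j)}$. Their union is the valuation ring of rank two composed of $O$ and $R/(z)$. For large $j$, the element $g_O$ is $z^\omega z'^{\mu'}$ times a unit of $R_j^h$, and it represents $\theta$ on $R_j$.

For $i>j$, the completion of $R/(z-z'^i)$ is the ring of integers of a finite extension of $K$, with uniformizer $z'$. It defines a point of $R_j$. Computing $\theta$ at this point in two ways gives
$$(i\alpha+\mu)\deg R\equiv(i\omega+\mu')\deg R\pmod\nu.$$
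Now use two consecutive values of $i$. ∎

**Proposition 5.4.** *If $\theta$ is locally monomial, then it is constant on $\mathcal B(\mathcal O_K)$.*

*Proof.* We first show that $R$ is good if all its quadratic transforms are good. Let $z_1,z_2$ be adapted parameters of $R$, and let $\Gamma$ be the exceptional curve of the blow-up. For a closed point $\eta\in\Gamma$, let $R_\eta$ be its local ring. Let $\eta_i$ be the point on the strict transform of $z_i=0$.

Choose adapted parameters $z_\eta,z'_\eta$ of $R_\eta$ such that $z_\eta$ defines $\Gamma$ and $z'_{\eta_i}$ defines the strict transform of $z_i=0$. Let $z_\eta^{\alpha_\eta}z_\eta'^{\,\mu_\eta}$ represent $\theta$ on $R_\eta$. Here $\mu_\eta=0$ unless $\eta=\eta_i$ and $z_i\mid\pi$. Write $\mu_i=\mu_{\eta_i}$.

Apply Lemma 5.3 to every $R_\eta$. The ring $O$ is always the local ring at the generic point of $\Gamma$, so $\omega$ is independent of $\eta$. The integers $\mu'_\eta$ are the orders of one non-zero rational section of the $\omega$-th power of the conormal bundle $\mathcal O_\Gamma(1)$. They therefore satisfy the balancing condition
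$$\sum_\eta\mu'_\eta\deg R_\eta=\omega\deg R.$$
Lemma 5.3 now gives $(\mu_1+\mu_2-\omega)\deg R\equiv0\bmod\nu$. Since $\deg R$ divides $\deg R_\eta$, it also gives
$$(\mu_1+\mu_2-\alpha_\eta)\deg R_\eta\equiv0\pmod\nu\qquad\text{for all }\eta.$$

Every point $y$ of $R$ extends to a point of some $R_\eta$, and then $\deg R_\eta$ divides $\langle y(z_\eta)\rangle_L$. In $R_\eta$, the monomial $z_1^{\mu_1}z_2^{\mu_2}$ is a unit times $z_\eta^{\mu_1+\mu_2}z_\eta'^{\,\mu_\eta}$. So this monomial represents $\theta$ on $R$, and $R$ is good.

If some infinitely near ring were not good, we would get an infinite sequence of quadratic transforms none of which is good. This contradicts Definition 5.2, applied to their union. So all infinitely near rings are good.

Finally, let $b$ be a rational point of $B$. On its local ring, $\theta$ is represented by a power of $\pi$. Apply Lemma 5.3 with $z=\pi$. It shows that $\theta=\frac{\omega}{\nu}\langle\pi\rangle_K$ on all sections through $b$, where $\omega$ is attached to the generic point of $B$. This value does not depend on $b$. ∎

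## 6. The norm theorem

We return to the setting of §4 and combine the preceding results.

**6.1.** Choose a finite free $\mathcal O_k[t]$-algebra $\mathcal A\subset F$ with fraction field $F$, and let $w$ be its rank. After scaling, $f$ has coefficients in $\mathcal A$. Choose $\Delta$ as in Lemma 2.5. Replacing it by its norm, we may assume that $\Delta\in\mathcal O_k[t]$.

**Proposition 6.2.** *Let $K/k$ be finite and let $\psi\in\mathcal O_K[u]$ be non-constant. Assume that there is $\rho>0$ with the following property.*

$(*)$ *Let $L/K$ be finite, and let $c\in\mathcal O_L$ be a zero of $\Delta\circ\psi$ with reduction $0$ or $1$. Then $\beta_L(\psi(c'))=\beta_L(\psi(c))$ for all $c'\in\mathcal O_L$ with $|c'-c|\le\rho$.*

*Then $\beta_K(\psi(0))=\beta_K(\psi(1))$.*

*Proof. Step 1: choice of the precision.* Let $\pi$ be a uniformizer of $K$, and choose $h_0\geq1$ with $|\pi|^{h_0}\le\rho$. We claim that there is $h\ge0$ with the following property. For every henselian valuation ring $O\supset\mathcal O_K$ in which $\pi$ is not a unit, and every $\tau\in O$, one of the following holds:

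- (i) $\Delta(\psi(\tau))$ divides $\pi^h$;
- (ii) $\Delta\circ\psi$ has a zero $c\in O$ with $\tau-c\in\pi^{h_0}O$.

To see this, let $\delta\in\mathcal O_K[u]$ be separable over $K$, with the same zeros as $\Delta\circ\psi$. Choose $a$ such that $\Delta\circ\psi$ divides $\pi^a\delta^a$ and $\pi^a\in(\delta,\delta')$. If $\pi^{2a+h_0}$ divides $\delta(\tau)$, then Hensel's lemma gives (ii). Otherwise (i) holds with $h=a+a(2a+h_0)$.

Put $m=hsd^s+1$. As $N>rd^2$, we may choose $s$ so large that
$$N^s>m\,w\,r^sd^s.\tag{6.2.1}$$

*Step 2: the variety of approximate zeros.* Write $f^{[s]}$ in a basis of $\mathcal A$ over $\mathcal O_k[t]$, and substitute $\psi(t)$ for $t$. This gives a system $\Phi$ of type $(wN^s,wr^s,d^s)$ over $\mathcal O_K[t]$. Let $K'$ be the maximal unramified extension of $K$ of degree prime to $\ell$, with residue field $\kappa$. Let $S$ be the $\kappa$-scheme attached to $\Phi$ in 3.1.

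For a geometric point $(T,x)$ of $S$, we regard $x$ as a vector of length $N^s$ over $\mathcal A\otimes_{\mathcal O_k[t]}\bar\Lambda$. We call $x$ *unimodular* if its entries generate the unit ideal. For fixed $T$, each of the finitely many maximal ideals imposes $N^s$ independent linear conditions on $x\bmod\pi$. By (6.2.1), the vectors which are not unimodular form a thin set.

Let $S^\circ\subset S$ be the open subset on which $x$ is unimodular and $T$ avoids those reductions of integral zeros of $\Delta\circ\psi$ which differ from $0$ and $1$. For $T\in\kappa$, put
$$b(T)=[L:K]^{-1}\beta_L(\psi([T]))\in\tfrac1\ell\mathbf Z/\mathbf Z,$$
where $L\subset K'$ is any finite extension of $K$ containing $[T]$. We must show that $b(0)=b(1)$. Steps 3 and 4 prove the following.

**Claim.** *Let $B$ be a smooth geometrically connected affine curve over $\kappa$, and let $B\to S^\circ$ be a morphism on which $T$ is non-constant. Then $b\circ T$ is constant on $B(\kappa)$.*

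*Step 3: lifting the curve.* Fix distinct points $P_1,P_2\in B(\kappa)$. After enlarging $K$ inside $K'$, the curve, the morphism and both points are defined over the residue field $\mathbf F_q$ of $K$. Lift $B$ to an integral smooth affine $\mathcal O_K$-scheme $\mathcal B=\operatorname{Spec}A$. By smoothness, the $q$-power Frobenius lifts to an $\mathcal O_K$-linear endomorphism of $A/\pi^m$. The direct limit along this endomorphism is flat over $\mathcal O_K/\pi^m$ and has perfect reduction. So it equals $\Lambda(\mathbf F_q[B]^{\mathrm{perf}})$.

The elements $[T^{1/p^m}]$ and $x$, their equations, and the unimodularity of $x$ are defined at a finite stage of the limit. We obtain $\tau\in A$ and a unimodular zero of $f^{[s]}$ over
$$\mathcal A\otimes_{\mathcal O_k[t]}A/\pi^m,\qquad t\mapsto\psi(\tau).$$
Here $\tau$ is a $p^m$-th power modulo $\pi^m$, and it reduces to $T^{q^j}$ for some $j$. In particular, $\tau$ is non-constant. Its reduction avoids the values excluded in Step 2, since they form a Frobenius stable set.

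Choose sections $y_i\in\mathcal B(\mathcal O_K)$ through $P_i$. By (3.1.1), we have $y_i(\tau)\equiv[T(P_i)]\bmod\pi^m$. After changing $\tau$ by an element of $\pi^mA$, both congruences are equalities. Define
$$\theta(y)=\beta_L(\psi(y(\tau)))\qquad\text{for }y\in\mathcal B(\mathcal O_L).$$
By Proposition 5.4, the Claim follows once $\theta$ is shown to be locally monomial.

*Step 4: $\theta$ is locally monomial.* Let $O$ be as in Definition 5.2, and apply Step 1 to $\tau\in O^h$.

In case (i), put $H=\operatorname{Frac}O^h$. It is an algebraic extension of $k(t)$ through $t\mapsto\psi(\tau)$. Let $H'$ be a factor of $F\otimes_{k(t)}H$. Its valuation ring is henselian and contains $\mathcal A$. Step 3 gives a vector $x$ of norm one over $H'$ with $\|f^{[s]}(x)\|\le|\pi|^m$. If $f$ were anisotropic over $H'$, then Lemma 2.5 and (2.3.1) would give $\|f^{[s]}(x)\|\ge|\pi|^{m-1}$. So $H$ is splitting, and hence so is a finite subextension of $H/k(t)$.

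Let $C$ be the curve of this subextension. By properness, we get a morphism $\operatorname{Spec}O^h[1/\pi]\to C$. It factors through an affine open set $U$ as in Proposition 4.3, on which we may assume $t$ to be regular. Let $g_O$ be the pull-back of $g$. For a sequence $(R_j)$ as in Definition 5.2, the finitely generated algebra $\mathcal O(U)$ maps to $R_j^h[1/\pi]$ for large $j$, with $t\mapsto\psi(\tau)$. By Proposition 4.3, $g_O$ represents $\theta$ on $R_j$.

In case (ii), put $K_0=K(c)\subset O^h[1/\pi]$, and let $n_0$ be the residue degree of $K_0/k$. By (4.2.1) and (4.2.2), the element $\beta_{K_0}(\psi(c))$ is killed by $[K_0k_\nu:K_0]=\nu/\gcd(\nu,n_0)$. So it equals $\frac1\nu\langle g_O\rangle_{K_0}$ for some $g_O\in K_0^\times$.

For large $j$ we have $c\in R_j^h$ and $\tau-c\in\pi^{h_0}R_j^h$. Let $y$ be a point of $R_j$. Then $y(c)$ is a zero of $\Delta\circ\psi$ with the same reduction as $y(\tau)$, so this reduction is $0$ or $1$. By $(*)$,
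$$\theta(y)=\beta_L(\psi(y(c)))=[L:K_0]\,\beta_{K_0}(\psi(c))=\tfrac1\nu\langle y(g_O)\rangle_L.$$
This proves the Claim.

*Step 5: $b$ is constant outside a finite set.* Apply Theorem 3.2 over the perfect closure of $\kappa(T)$ to the system $\Phi([T],x)$, viewed as a system with no parameter. It shows that the generic fibre of $S^\circ\to\mathbf A^1$ contains a geometrically irreducible subvariety. Spread it out to a smooth locally closed subvariety $W\subset S^\circ$.

Then $W$ is geometrically irreducible, and so are all but finitely many fibres of $W\to\mathbf A^1$. Hence all but finitely many elements of $\kappa$ lift to $W(\kappa)$. By Bertini's theorem, any two points of $W(\kappa)$ lie on a smooth geometrically connected affine curve in $W$. By the Claim, $b$ takes a single value $b_*$ outside a finite subset of $\kappa$.

*Step 6: the values at $0$ and $1$.* Let $\epsilon\in\{0,1\}$. Apply Theorem 3.2 over $\kappa$ to $\Phi((\epsilon+t)^{p^m},x)$. By (3.1.1), the map $((\epsilon+T)^{p^m},x)$ sends the resulting variety $Y$ to $S$. It sends a general point $P\in Y_0(\kappa)$ to a point of $S^\circ$ over $\epsilon$.

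As $Y$ is smooth and $T\neq0$ on $Y$, there is a smooth connected affine curve $B\subset Y$ through $P$ which maps to $S^\circ$ and dominates $\mathbf A^1$. It has a rational point, so it is geometrically connected and has infinitely many rational points. The Claim gives $b(\epsilon)=b_*$. Hence $b(0)=b(1)$. ∎

**Proposition 6.3.** *We have $\mathcal N=k(t)^\times$.*

*Proof.* We show that $\beta=0$. Choose $0<\rho<1$ smaller than the distance between any two distinct zeros of $\Delta$. Let $K/k$ be finite and let $z\in\mathcal O_K$ be a zero of $\Delta$. We first prove that $\beta_K$ is constant on
$$\mathbf D=\{c\in K\mid|c-z|\le\rho\}.$$

Let $c\neq c'$ be points of $\mathbf D$ with $|c-z|=|c'-z|$, and put $\psi=c+(c'-c)u$. Then $\Delta\circ\psi$ has no zero reducing to $0$ or $1$. Proposition 6.2 gives $\beta_K(c)=\beta_K(c')$. So on $\mathbf D$ the value $\beta_K(c)$ depends only on $|c-z|$.

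Next we compare different radii. By Lemma 2.6, we may replace $K$ by an unramified extension of degree prime to $\ell$ such that $f'$ becomes isotropic over a totally ramified extension of $K$. Let $Q$ be an Eisenstein polynomial defining that extension. For $c\in\mathbf D\setminus\{z\}$, put
$$\psi=z+(c-z)\,Q(u)/Q(1).$$
The integral zeros of $\Delta\circ\psi$ are the roots of $Q$. If $L$ contains one of them, then $\beta_L=0$ by (4.2.2). So $(*)$ holds, and $\beta_K(c)=\beta_K(\psi(0))$. We have $|\psi(0)-z|=|\pi|\,|c-z|$, where $\pi$ is a uniformizer of $K$. It follows that $\beta_K$ is constant on $\mathbf D\setminus\{z\}$.

This holds for every finite extension of $k$ containing $z$. By Lemma 4.4, $\beta_K$ is constant on all of $\mathbf D$.

Since $\rho$ is independent of $K$, condition $(*)$ now holds for every $K$ and every $\psi$. Taking $\psi$ linear, we see that $\beta_K$ is constant on $\mathcal O_K$.

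The same argument applies to the coordinate $1/t$. It shows that $\beta(N_{K(t)/k(t)}(1/t-c))$ is independent of $c\in\mathcal O_K$. Comparing with $c=0$ gives $\beta_K(1/c)=0$ for all non-zero $c\in\mathcal O_K$. In particular, $\beta_K(1)=0$. So $\beta_K=0$ for all $K$, and $\beta=0$. ∎

**Theorem 6.4.** *Let $E$ be a $p$-adic function field in $n\ge1$ variables, and let $X\subset\mathbf P^{N-1}_E$ be defined by $r$ forms of degree $d$. If $N>rd^{n+1}$, then $N_1(X/E)=E^\times$. In particular, $E$ has property $C^1_{n+1}$.*

*Proof.* The group $E^\times$ is generated by the elements which are transcendental over $\mathbf Q_p$. Let $t$ be such an element. Let $F$ be the algebraic closure of $\mathbf Q_p(t)$ in $E$, and let $k$ be its field of constants.

Lemma 2.4 gives a system $f$ over $F$ of type $(N',r',d)$ with $N'>r'd^2$. Whenever $f$ is isotropic over a finite extension $F'/F$, the scheme $X$ has a point over $E\otimes_FF'$.

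By Proposition 6.3, $t$ is a product of norms from finite splitting extensions $H/k(t)$. Norms commute with base change. So in $F$ the element $t$ is a product of norms from the factors of the algebras $F\otimes_{k(t)}H$, and $f$ is isotropic over each factor. A further base change to $E$ gives $t\in N_1(X/E)$.

The last assertion follows because every finite extension of $E$ is again a $p$-adic function field in $n$ variables. ∎

**Remark 6.5.** For $n=r=1$, the inequality $N>d^2$ cannot be weakened. Let $d$ be prime, and let $X$ be defined over $k(t)$ by the reduced norm of a central division algebra of degree $d$ over $k$. This form has $d^2$ variables. If it is isotropic over a finite extension of $k(t)$, then it is isotropic over the residue fields at all places above $t=0$. These fields have degree divisible by $d$ over $k$. Hence the order at $t=0$ of every element of $N_1(X/k(t))$ is divisible by $d$.
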